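\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Short proofs for the Tur\'an number of ordered forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\ex}{ex}
\newcommand{\eps}{\varepsilon}
\newcommand{\subs}{\subseteq}

\begin{document}

\maketitle

\begin{abstract}
The extremal number $\ex(n,P)$ of a 0-1 pattern $P$ is the largest number of 1-entries in an $n$-by-$n$ 0-1 matrix that avoids $P$. Acyclic patterns correspond to ordered forests of interval chromatic number 2. Kor\'andi, Tardos, Tomon and Weidert showed by a density-increment argument that $\ex(n,P)\le n^{1+o(1)}$ whenever $P$ is vertically degenerate. We give a short proof that uses only counting and one induction on the pattern. It also improves their bound to $n2^{O(\sqrt{\log n})}$, which is best possible for this class. A separate short argument with entropy gives the same bound for every acyclic pattern, as conjectured by Pettie and Tardos.
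\end{abstract}

\section{Introduction}

An \emph{ordered graph} is a graph whose vertices are linearly ordered. Its \emph{Tur\'an number} $\ex_<(n,H)$ is the largest number of edges in an $n$-vertex ordered graph with no order-preserving copy of $H$. This function can be as small as $n^{1+o(1)}$ only if $H$ is a forest of \emph{interval chromatic number 2}, meaning that its vertex set splits into two independent intervals. Pach and Tardos \cite{PT06} conjectured that all such forests have Tur\'an number $n(\log n)^{O(1)}$.

We will work with the matrix form of the problem. The \emph{weight} of a 0-1 matrix is the number of its 1-entries. A matrix \emph{contains} a pattern $P$ if it has a submatrix of the same size as $P$ with a 1 wherever $P$ has one. For $P$ of positive weight, $\ex(n,P)$ is the largest weight of an $n$-by-$n$ 0-1 matrix that does not contain $P$. Let $H_P$ be the ordered bipartite graph whose vertices are the rows of $P$ followed by its columns, and whose edges are the 1-entries. We call $P$ \emph{acyclic} if $H_P$ is a forest. By \cite{PT06},
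\begin{equation}\label{eq:graphs}
\ex_<(n,H_P)=O(\ex(n,P)\log n).
\end{equation}

Pettie and Tardos \cite{PT25} disproved the Pach--Tardos conjecture. They showed that both of the acyclic patterns
\[
S_0=\begin{pmatrix}1&&1&\\1&&&1\\&1&&1\end{pmatrix}
\qquad\text{and}\qquad
S_1=\begin{pmatrix}1&&&1\\1&&1&\\&1&&1\end{pmatrix}
\]
have extremal number at least $n2^{\sqrt{\log n}-O(\log\log n)}$, and they proposed a replacement.

\begin{conjecture}[Pettie--Tardos \cite{PT25}, strong form]\label{conj}
Every acyclic pattern $P$ satisfies $\ex(n,P)\le n2^{O(\sqrt{\log n})}$.
\end{conjecture}

The first general result in this direction is due to Kor\'andi, Tardos, Tomon and Weidert \cite{KTTW}. Every pattern with a single row is \emph{class-$s$} for all $s\ge0$. A pattern with more rows is \emph{class-$s$}, where $s\ge1$, if a horizontal line cuts it into two class-$(s-1)$ patterns so that at most one column has 1-entries on both sides of the line. A pattern is \emph{vertically degenerate} if it is class-$s$ for some $s$. For example, $S_0$ and $S_1$ are class-2. The main theorem of \cite{KTTW} says that $\ex(n,P)\le n^{1+o(1)}$ for vertically degenerate $P$, and more precisely that
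\begin{equation}\label{eq:old}
\ex(n,P)\le n2^{O(\log^{s/(s+1)}n)}\qquad\text{if $P$ is class-$s$.}
\end{equation}
Its proof finds a well-structured submatrix in a minimal counterexample, and then runs a density-increment argument inside an induction on $s$. More recently, Gishboliner and Li \cite{GL} used entropy and branching random walks to prove $\ex(n,P)\le n^{1+O(1/\log\log n)}$ for all acyclic $P$. This implies the qualitative theorem of \cite{KTTW}, but not \eqref{eq:old}.

\medskip
Our main purpose is to give a simple proof of the following theorem.

\begin{theorem}\label{thm:main}
If $P$ is vertically degenerate, then $\ex(n,P)\le n2^{O(\sqrt{\log n})}$.
\end{theorem}

This contains \eqref{eq:old} for $s=1$ and improves it for every $s\ge2$. (For $s=0$, \eqref{eq:old} is the trivial bound $O(n)$ for a single row.) The examples $S_0$ and $S_1$ show that $\sqrt{\log n}$ cannot be replaced by a function of smaller order.

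From \cite{KTTW} we keep two ideas: each column of the pattern is confined to its own interval, and copies of the two parts of the pattern are glued along their common column. The difference is that we never pass to a denser submatrix. We choose all the scales for the rows in advance, by one application of the pigeonhole principle. The induction then becomes a deletion argument with no numerical parameters. Nested partitions into intervals, and the classification of 1-entries by the levels at which they branch, appear in the work of Janzer, Janzer, Magnan and Methuku \cite{JJMM}. Nested partitions are also used in \cite{GL} to split neighborhoods among sibling intervals, much as in our final count.

At the price of a little entropy and a much larger constant in the exponent, degeneracy can be dropped. This proves Conjecture~\ref{conj}, which to our knowledge was open.

\begin{theorem}\label{thm:all}
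If $P$ is acyclic, then $\ex(n,P)\le n2^{O(\sqrt{\log n})}$.
\end{theorem}

Section~\ref{sec:frame} gives the deletion argument for one choice of column intervals. Section~\ref{sec:reduce} deduces an explicit form of Theorem~\ref{thm:main}. These two sections are the whole proof of that theorem, and they use no outside results. Theorem~\ref{thm:all} is proved independently in Section~\ref{sec:all}, and Section~\ref{sec:remarks} has some remarks.

\medskip
\noindent{\bf Notation.} Logarithms are to base 2, and $[n]=\{1,\dots,n\}$. We identify an $n$-by-$n$ 0-1 matrix with the set of positions $(r,c)$ of its 1-entries, so deleting a 1-entry means changing it to 0.

\section{The special case of a single frame}\label{sec:frame}

Fix a \emph{frame}, that is, a sequence $J_1<\dots<J_k$ of disjoint intervals of columns. A row of a matrix $B$ is \emph{full} if it has a 1-entry in each of these intervals. Let $Q$ be a pattern with $k$ columns. A \emph{copy} of $Q$ in $B$ is a submatrix of the same size as $Q$ that takes its $y$'th column from $J_y$ for every $y\in[k]$, has a 1 wherever $Q$ does, and has no all-zero column. (The last condition matters only if $Q$ has an all-zero column.)

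Fix also $s+1$ partitions of the rows into intervals, numbered $0,\dots,s$, each refining the next. The intervals of the $j$'th partition are the \emph{$j$-bands}. A set of 1-entries is \emph{thin} if, for some $j\in[s]$, any two of its members that share a column and a $j$-band also share a $(j-1)$-band.

\begin{lemma}\label{lem:delete}
Let $0\le j\le s$, and let $Q$ be a class-$j$ pattern with $k$ columns. Suppose that no copy of $Q$ in $B$ lies within one $j$-band. Then we can delete at most $2^j-1$ thin subsets of $B$, all lying in the columns of the frame, so that no full row remains.
\end{lemma}

\begin{proof}
We use induction on $j$. If $Q$ has one row, then a full row would give a copy of $Q$, so nothing needs to be deleted. Otherwise $j\ge1$, and $Q$ is cut into class-$(j-1)$ patterns $Q'$ (above) and $Q''$ (below). Choose $b\in[k]$ so that no column except possibly the $b$'th has 1-entries in both parts.

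Let $U'$ consist of the 1-entries of $B$ that appear in the $b$'th column of some copy of $Q'$ lying within one $(j-1)$-band. Define $U''$ in the same way from $Q''$. Then $B\setminus U'$ has no copy of $Q'$ within one $(j-1)$-band. By induction, it has a subset $X'$, the union of at most $2^{j-1}-1$ thin sets in the columns of the frame, whose deletion leaves no full row in $B\setminus U'$. Similarly, we obtain $X''$ for $B\setminus U''$.

We claim that $U'\cap U''$ is thin. If not, it has two members in the same column $c$ and the same $j$-band, but in different $(j-1)$-bands. The upper of these two bands contains a copy of $Q'$, the lower one contains a copy of $Q''$, and both copies have $c$ as their $b$'th column. Take the rows of both copies. For each $y\in[k]$, take the $y$'th column of the first copy if $Q'$ has a 1-entry in column $y$, and that of the second copy otherwise. This gives a copy of $Q$ within one $j$-band, a contradiction.

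Now delete $X'$, $X''$ and $U'\cap U''$ from $B$, a total of at most $2^j-1$ thin sets. Suppose that some row is still full, and pick a surviving 1-entry of this row in each $J_y$. The one in $J_b$ is outside $U'$ or outside $U''$, say outside $U'$. The others are outside $U'$ as well, because $U'$ lies in the columns of $J_b$. So the row is full in $(B\setminus U')\setminus X'$, contrary to the choice of $X'$.
\end{proof}

\section{Reduction to a single frame}\label{sec:reduce}

We now prove Theorem~\ref{thm:main} in the following form.

\begin{theorem}\label{thm:explicit}
Let $s\ge1$ and $n\ge2$. Every class-$s$ pattern $P$ with $k$ columns satisfies
\[ \ex(n,P)\le 4n\cdot2^{s(k+s+2)\lceil\sqrt{\log n}\,\rceil}. \]
\end{theorem}

Put $L=\lceil\sqrt{\log n}\,\rceil$ and $K=2^L$, so that $K^L\ge n$ and $L\le K/2$. For $0\le i\le L$, cut $[n]$ after every multiple of $K^i$, and call the pieces \emph{$i$-intervals}. The $0$-intervals are singletons, the only $L$-interval is $[n]$, and each $(i+1)$-interval is a union of at most $K$ $i$-intervals.

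\begin{proof}
Let $A$ be an $n$-by-$n$ matrix that does not contain $P$. Write $w$ for its weight and $w_c$ for the weight of its column $c$. Set $D=K^{k+s+2}$. We have to show that $w\le4nD^s$.

\smallskip
We first choose the bands. Ignore the columns of weight at most $D^s$. For each remaining 1-entry $(r,c)$ and each $0\le j\le s$, let $i_j$ be the largest $i$ such that column $c$ has at most $D^j$ 1-entries in the $i$-interval of rows containing $r$. Then $0\le i_0\le\dots\le i_s<L$. Fix a sequence $(i_0,\dots,i_s)$ of this form that occurs most often, and let $E$ be the set of 1-entries that produce it. Thus
\begin{equation}\label{eq:large}
w\le nD^s+L^{s+1}|E|.
\end{equation}
Let the $j$-bands be the $i_j$-intervals of rows.

Every thin subset of $E$ has at most $Kw_c/D$ members in column $c$. Indeed, let $j$ witness its thinness. By the maximality of $i_j$, each $j$-band that meets $E$ in column $c$ lies in an $(i_j+1)$-interval holding more than $D^j$ of the $w_c$ 1-entries of this column. So there are at most $Kw_c/D^j$ such $j$-bands. In each of them, the members of the thin set in column $c$ lie in a single $(j-1)$-band, so there are at most $D^{j-1}$ of them by the definition of $i_{j-1}$.

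\smallskip
Next, consider all frames made of $k$ distinct $i$-intervals inside a common $(i+1)$-interval, where $0\le i<L$. Apply Lemma~\ref{lem:delete} to each of these frames, with $B=E$, $Q=P$ and $j=s$, and delete from $E$ all the thin sets obtained. A column belongs to at most $LK^{k-1}\le K^k$ of the frames, so at most $2^sK^{k+1}w/D$ 1-entries are deleted in total.

What remains has no full row for any of these frames. In other words, inside each $(i+1)$-interval, the remaining 1-entries of a row occupy at most $k-1$ of the $i$-intervals. Hence every row retains at most $(k-1)^L\le K^k$ 1-entries, and
\[ |E|\le 2^sK^{k+1}w/D+nK^k. \]
Substituting this into \eqref{eq:large} and using $L\le K/2$, we get $w\le nD^s+w/2+nD$. Therefore $w\le4nD^s$.
\end{proof}

\section{The case of arbitrary acyclic patterns}\label{sec:all}

For a general acyclic pattern we confine both the rows and the columns to intervals. The difficulty is that choosing the intervals on one side may unbalance the other. Gishboliner and Li \cite{GL} showed that approximate balance on both sides is enough to embed any tree, and they used the chain rule to spread the loss of balance over many levels. We use both of their ideas. The new ingredient is that every row and column gets its own hierarchy, defined by the ranks of its 1-entries. A typical level of such a hierarchy can be described in $O(\sqrt{\log n})$ bits.

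We need the chain rule for entropy and the following consequence of Pinsker's inequality (see \cite{CT}): every probability distribution $p$ on $[q]$ satisfies $(1/q-\min p)^2\le\log q-H(p)$.

Suppose the strings in $[q]^T$ are colored. For $t\in[T]$, a \emph{$t$-line} is a set of $q$ strings of the same color that agree in their first $t-1$ letters and have distinct $t$'th letters. The next lemma is a variant of the averaging lemma of \cite{GL}.

\begin{lemma}\label{lem:lines}
Suppose that at most $M$ colors are used. Let $\eps_t$ be the proportion of strings left uncovered by a maximal family of disjoint $t$-lines. Then $\frac1T\sum_{t=1}^T\eps_t\le q\sqrt{(\log M)/T}$.
\end{lemma}

\begin{proof}
Let $Y$ be a uniformly random string and $Z$ its color. Let $p_t$ be the conditional distribution of $Y_t$ given $Z,Y_1,\dots,Y_{t-1}$, and put $\delta_t=1/q-\min p_t$. Among the strings with a given color and given first $t-1$ letters, the uncovered proportion is $1-q\min p_t$. Hence $\eps_t=q\,\mathbb E\delta_t$. Pinsker's inequality and the chain rule give
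\[ \sum_{t=1}^T\mathbb E\delta_t^2\le T\log q-H(Y\mid Z)=H(Z)\le\log M, \]
and the lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By adding rows, columns and 1-entries, we may assume that $P$ is $k$-by-$k$ with $k\ge2$ and that $H_P$ is a tree. Put $q=2k-1$, the weight of $P$. We keep $L$, $K$ and the $i$-intervals from Section~\ref{sec:reduce}. Let $T=CL$, where $C$ is a large integer depending only on $k$. We will show that every $n$-by-$n$ matrix $A$ of weight $w\ge Cnq^T$ contains $P$. This suffices, because $Cq^T=2^{O(\sqrt{\log n})}$.

\smallskip
\emph{Labels.} Divide the 1-entries of each row, from left to right, into \emph{runs} of size $q^T$, with fewer than $q^T$ left over. Index the members of each run by $[q]^T$ in lexicographic order. For $t\in[T]$, a \emph{$t$-group} consists of the members of a run with given first $t-1$ letters. The $t$'th letter splits it into $q$ \emph{children} of equal size, numbered from left to right.

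The \emph{height} of a group or child is the least $i$ such that its columns lie in one $i$-interval. A group is \emph{good} if all its children have the same height as the group, and \emph{bad} otherwise. Along the chain of groups and children containing a given 1-entry, the height drops at most $L$ times. In a bad group, it drops at the next step for at least a $1/q$ fraction of the members. So there are at most $qLw$ pairs $(e,t)$ such that the 1-entry $e$ lies in a bad $t$-group.

Consider a good $t$-group of height $i$, and note that $i\ge1$. None of its children lies in one $(i-1)$-interval. So for each $y\in[q]$ we can choose a multiple $z_y$ of $K^{i-1}$ that lies weakly between the first and last columns of the $y$'th child. Put $z=(z_1,\dots,z_q)$, and give the members of the $y$'th child the \emph{$t$'th horizontal label} $(z,y)$. These labels have two properties.
\begin{itemize}
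\item[(a)] If $y'\ge y+2$, then any 1-entry labeled $(z,y)$ is strictly to the left of any 1-entry labeled $(z,y')$, because column $z_{y+1}$ lies strictly between them.
\item[(b)] At most $qLK^q$ different horizontal labels occur in a column $c$. Indeed, once $i$ is known, each $z_y$ is one of at most $K$ multiples of $K^{i-1}$ in the $i$-interval containing $c$.
\end{itemize}
Define \emph{vertical} runs, groups and labels in the same way, with rows and columns exchanged.

\smallskip
\emph{Lines.} Choose $t,u\in[T]$ uniformly and independently. Color the 1-entries by their $u$'th vertical labels, using one extra color for those that have none. This coloring does not depend on $t$. By the vertical version of (b), each row sees at most $qLK^q+1\le2^{3qL}$ colors. In every horizontal run, fix a maximal family of disjoint $t$-lines, and call them \emph{horizontal lines}. Symmetrically, color by the $t$'th horizontal labels and fix a maximal family of disjoint $u$-lines in every vertical run. These are the \emph{vertical lines}.

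A 1-entry is \emph{sound} if it has a $t$'th horizontal label and a $u$'th vertical label, and lies on both a horizontal and a vertical line. In each direction, a 1-entry can fail by being outside the runs, by lying in a bad group, or by being left uncovered in its run. By the estimates above and Lemma~\ref{lem:lines}, the expected number of unsound 1-entries is at most
\[ 2\left(nq^T+\frac{qLw}T+qw\sqrt{\frac{3qL}T}\right)\le2w\left(\frac{1+q}C+q\sqrt{\frac{3q}C}\right)<\frac w{(2q)^{q+1}} \]
if $C$ is large enough. Fix $t$ and $u$ for which the number of unsound 1-entries is below this last bound.

A \emph{step} moves from a 1-entry to any member of its horizontal or vertical line, possibly itself. At most $(2q)^{q+1}$ 1-entries are within $q+1$ steps of a given one, and steps are reversible. So there is a 1-entry $e_0$ such that everything within $q+1$ steps of it is sound.

\smallskip
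\emph{The embedding.} Suppose a sound 1-entry has horizontal label $(z,y)$ and vertical label $(z',x)$. Its horizontal line is monochromatic and meets every child of its $t$-group. So one step within its row can change $y$ to any value in $[q]$ while preserving $z$, $z'$ and $x$. Likewise, one step within its column can change $x$ arbitrarily while preserving $z$, $z'$ and $y$.

List the $q$ edges of the tree $H_P$ so that each edge after the first joins a vertex already seen to a new one. In this order, we map each 1-entry $(a,b)$ of $P$ to a 1-entry of $A$ with $x=2a-1$ and $y=2b-1$. We reach the first image in two steps from $e_0$. Each later 1-entry of $P$ shares a row or column with an earlier one, and we reach its image by one step, in that same direction, from the earlier image. All images are within $q+1$ steps of $e_0$, so all these steps are available, and $z$ and $z'$ never change.

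By construction, 1-entries in a common row or column of $P$ have their images in a common row or column of $A$, respectively. By (a) and its vertical version, these $k$ rows and $k$ columns are distinct and in the correct order. Thus $A$ contains $P$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Together with the lower bound of \cite{PT25}, Theorem~\ref{thm:explicit} gives $\ex(n,S_1)=n2^{\Theta(\sqrt{\log n})}$. The upper bound from \eqref{eq:old} was $n2^{O(\log^{2/3}n)}$. For $S_0$, an upper bound of the right form was already obtained in \cite{KTTW} by a separate argument.

\medskip
The constant in the exponent must depend on the pattern, since Pettie and Tardos \cite{PT25} found, for every $c$, an acyclic pattern with extremal number $\Omega(n2^{c\sqrt{\log n}})$. Theorem~\ref{thm:explicit} gives a constant that is quadratic in the dimensions of a vertically degenerate pattern. The proof of Theorem~\ref{thm:all} gives only $k^{O(k)}$ for a $k$-by-$k$ acyclic pattern. We do not know whether a polynomial in $k$ suffices in general.

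\medskip
Finally, Theorem~\ref{thm:all} and \eqref{eq:graphs} yield the following statement about ordered graphs. Its analogue for edge-ordered forests was proved by Kucheriya and Tardos \cite{KT}.

\begin{corollary}
Every ordered forest $H$ of interval chromatic number 2 satisfies $\ex_<(n,H)\le n2^{O(\sqrt{\log n})}$.
\end{corollary}

\end{document}
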